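# A proof of Chenciner's conjecture on centered co-circular central configurations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that the bodies of a central configuration of the Newtonian $n$-body problem lie on a circle whose center is their center of mass. We prove, for every $n$, that the masses are equal and the bodies form a regular polygon. This answers a question of Chenciner, previously settled for $n\le 6$. The theorem holds for every potential $r^{-\alpha}$ with $0<\alpha\le1$. The proof adapts the idea of Polyanskiy, Rigollet and Yao of integrating the mean field by parts across the gap between two consecutive particles.

## 1. Introduction

Let $n\ge2$, let $m_1,\dots,m_n>0$, and let $q_1,\dots,q_n\in\mathbb R^2$ be distinct points with center of mass $c$. They form a *central configuration* for the exponent $\alpha\ge0$ if, for some $\lambda\in\mathbb R$,

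$$
\sum_{j\ne i}m_j\frac{q_i-q_j}{|q_i-q_j|^{\alpha+2}}=\lambda\,(q_i-c),\qquad i=1,\dots,n. \tag{1}
$$

Newtonian gravity is the case $\alpha=1$, and point vortices are the case $\alpha=0$. A central configuration is *centered co-circular* if all the $q_i$ lie on a circle with center $c$. These configurations give the rigidly rotating solutions in which all bodies follow the same orbit. The regular $n$-gon with equal masses is an example.

In 2001, in his study of choreographies, Chenciner [2] asked whether this is the only example in the Newtonian problem. The affirmative answer is known as Chenciner's conjecture; see [5] for a statement from October 2026. The question, with a general exponent, is Problem 12 in the list of Albouy, Cabral and Santos [1].

### Previous results

For arbitrary masses in the Newtonian problem, the conjecture was known for $n\le6$.

- Hampton [6] proved the case $n=4$, and Llibre and Valls [8] treated $n=5$.
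- Wang [13] proved it for $n\le6$. He also proved it for each fixed $n$ when $\alpha$ is sufficiently small in terms of $n$.

For general $n$, the known results concern special masses, special shapes, or vortices.

- Perko and Walter [9] showed that a regular $n$-gon with $n\ge4$ is central only if the masses are equal.
- Cors, Hall and Roberts [4] showed that there is at most one centered co-circular configuration for given masses in a given cyclic order. This settles the case of equal masses. They also settled the case $\alpha=0$.
- Corbera and Valls [3] treated the case in which all masses but one are equal. Tang and Zhu [11, 12] treated two or three exceptional masses, and masses taking only two values.
- Hampton [7] proved a local uniqueness result for the regular polygon.

### New results

**Theorem 1.** *Let $0<\alpha\le1$ and $n\ge2$. Every centered co-circular central configuration of $n$ positive masses is a regular $n$-gon with equal masses. In particular, Chenciner's conjecture holds for all $n$.*

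We deduce this from a criterion for weighted mean-field models on the circle. Call a $2\pi$-periodic function $w$ on $\mathbb R\setminus2\pi\mathbb Z$ *admissible* if

$$
w(\theta)=\int_0^\infty\frac{\cosh (s(\pi-\theta))}{\cosh(\pi s)}\,\sigma(s)\,ds,\qquad 0<\theta<2\pi, \tag{2}
$$

for a bounded nonincreasing function $\sigma:(0,\infty)\to(0,\infty)$. An admissible function is smooth, positive and even.

**Theorem 2.** *Let $w$ be admissible and $n\ge2$. Suppose that positive weights $m_i$ and distinct angles $\theta_i\in\mathbb R/2\pi\mathbb Z$ satisfy, for some constant $\Lambda$ and all $i$,*

$$
\sum_{j\ne i}m_j\,w(\theta_j-\theta_i)=\Lambda,
\qquad
\sum_{j\ne i}m_j\,w'(\theta_j-\theta_i)=0. \tag{3}
$$

*Then the weights are equal and the angles are equally spaced.*

### The method

Polyanskiy, Rigollet and Yao [10] prove synchronization for mean-field models on the circle from the following observation. At an equilibrium, the field $\chi$ vanishes at two consecutive particles $a<b$. Integration by parts across the gap then gives

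$$
\chi'(a)+\chi'(b)=\int_a^b\chi'''(y)\,\frac{(y-a)(b-y)}{b-a}\,dy .
$$

Thus the data at the two ends of a gap equal the integral of a higher derivative against a nonnegative weight.

We use the same device one order lower. We apply it to the potential generated by all bodies except the two that bound the gap. The equations (3) determine the boundary terms, and each of the other bodies contributes positively to the integral.

In [10], the identity is summed over all gaps and estimated by an $L^1$ norm. Here the estimate must be an equality for the regular polygon. We therefore choose a single gap, one that minimizes the ratio of a mass to the length of an adjacent gap. A telescoping argument then rewrites the identity as a vanishing sum of nonnegative terms.

## 2. Reduction of Theorem 1 to Theorem 2

The first step is standard; see [4]. After a translation and a scaling, assume that $c=0$ and $q_i=(\cos\theta_i,\sin\theta_i)$. Write $r_{ij}=|q_i-q_j|$. Since $(q_i-q_j)\cdot q_i=r_{ij}^2/2$, the radial and tangential components of (1) are

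$$
\sum_{j\ne i}m_jr_{ij}^{-\alpha}=2\lambda,
\qquad
\sum_{j\ne i}m_j\,r_{ij}^{-\alpha-2}\sin(\theta_j-\theta_i)=0 .
$$

Put

$$
w_\alpha(\theta)=(2-2\cos\theta)^{-\alpha/2}=|2\sin(\theta/2)|^{-\alpha}.
$$

Then $w_\alpha'(\theta)=-\alpha\sin\theta\,(2-2\cos\theta)^{-\alpha/2-1}$. For $\alpha>0$, the two equations above are therefore (3) with $w=w_\alpha$. So Theorem 1 follows from Theorem 2 and the next lemma.

**Lemma 3.** *For $0<\alpha\le1$, the function $w_\alpha$ is admissible. In the Newtonian case, $\sigma\equiv1$.*

*Proof.* The substitution $u=e^y$ and Euler's beta integral give

$$
\int_{\mathbb R}\frac{e^{ity}\,dy}{(2\cosh(y/2))^{\alpha}}
=\int_0^\infty\frac{u^{\alpha/2+it-1}}{(1+u)^\alpha}\,du
=\frac{|\Gamma(\alpha/2+it)|^2}{\Gamma(\alpha)} .
$$

By Fourier inversion,

$$
(2\cosh(y/2))^{-\alpha}=\frac1{2\pi\Gamma(\alpha)}\int_{\mathbb R}|\Gamma(\alpha/2+it)|^2e^{-ity}\,dt .
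$$

Stirling's formula gives $|\Gamma(\alpha/2+it)|^2=O(|t|^{\alpha-1}e^{-\pi|t|})$ as $|t|\to\infty$. Both sides are therefore holomorphic in the strip $|\operatorname{Im}y|<\pi$, and they agree there.

Take $y=i(\theta-\pi)$ and use $|\Gamma(1/2+is)|^2=\pi/\cosh(\pi s)$. This gives (2) with

$$
\sigma(s)=\frac1{\Gamma(\alpha)}\left|\frac{\Gamma(\alpha/2+is)}{\Gamma(1/2+is)}\right|^2 .
$$

For $\alpha=1$ this function equals $1$. In general, the classical product formula

$$
|\Gamma(x+is)|^2=\Gamma(x)^2\prod_{k\ge0}\Big(1+\frac{s^2}{(k+x)^2}\Big)^{-1}\qquad(x>0)
$$

shows that

$$
\sigma(s)=\sigma(0)\prod_{k\ge0}\frac{1+s^2/(k+1/2)^2}{1+s^2/(k+\alpha/2)^2}.
$$

When $\alpha\le1$, every factor is nonincreasing in $s\ge0$. Hence $\sigma$ is positive, bounded and nonincreasing. $\square$

For the rest of the paper, fix an admissible $w$ and put

$$
\nu(t)=\frac{\sigma(|t|)}{1+e^{2\pi t}}>0\qquad(t\ne0).
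$$

For $0<\theta<2\pi$ and $s>0$, formula (2) and the definition of $\nu$ give

$$
w(\theta)=\int_{\mathbb R}e^{t\theta}\nu(t)\,dt,\qquad
\nu(-t)=e^{2\pi t}\nu(t),\qquad
\nu(s)+\nu(-s)=\sigma(s). \tag{4}
$$

The function $e^{t\theta}\nu(t)$ decays exponentially as $t\to\pm\infty$, locally uniformly in $\theta\in(0,2\pi)$. So we may differentiate under the integral sign.

## 3. The gap identity

A *gap* is an arc between two consecutive bodies. Fix a gap and let $h\in(0,2\pi)$ be its length. Rotate the configuration and relabel the bodies $0,\dots,n-1$ so that their angles are

$$
0=x_0<x_1<\dots<x_{n-1}=2\pi-h .
$$

The chosen gap is then $[-h,0]$ modulo $2\pi$, and it joins body $n-1$ to body $0$. Denote the gap lengths by

$$
d_j=x_j-x_{j-1}\quad(1\le j\le n-1),\qquad d_n=h .
$$

Define

$$
p(u)=e^u-1-u,\qquad S(t)=\sum_{j=1}^{n-2}m_je^{tx_j}.
$$

Note that $p(u)>0$ for $u\ne0$. Empty sums are zero.

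**Lemma 4.** *If (3) holds, then*

$$
\int_{\mathbb R}p(th)\,S(t)\,\nu(t)\,dt=(m_{n-1}-m_0)\,w(h)-m_{n-1}\,h\,w'(h). \tag{5}
$$

*Proof.* Let

$$
V(y)=\sum_{j=1}^{n-2}m_jw(x_j-y)
$$

be the potential of the bodies that do not bound the gap. For $y\in[-h,0]$, all the arguments $x_j-y$ lie in $(0,2\pi)$. So $V$ is smooth on this interval, and integration by parts gives

$$
\int_{-h}^0(y+h)V''(y)\,dy=V(-h)-V(0)+hV'(0). \tag{6}
$$

Apply the first equation of (3) at bodies $n-1$ and $0$, and the second at body $0$. Since $w(2\pi-h)=w(h)$ and $w'(2\pi-h)=-w'(h)$, we get

$$
V(-h)=\Lambda-m_0w(h),\qquad V(0)=\Lambda-m_{n-1}w(h),\qquad V'(0)=-m_{n-1}w'(h).
$$

Thus the right sides of (5) and (6) agree.

By (4), $V(y)=\int_{\mathbb R} e^{-ty}S(t)\nu(t)\,dt$. Moreover,

$$
\int_{-h}^0(y+h)\,t^2e^{-ty}\,dy=p(th).
$$

By Tonelli's theorem, the left sides agree as well. $\square$

## 4. Two lemmas on the kernel

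This section does not involve the configuration. Let

$$
B(u)=\frac{u}{1-e^{-u}},\qquad B(0)=1 .
$$

This smooth function satisfies

$$
B(u)-B(-u)=u,\qquad 0<B'(u)<1,\qquad B'\text{ is increasing}. \tag{7}
$$

The first identity is immediate. It implies $B'(u)+B'(-u)=1$, and in particular $B'(0)=1/2$. The other two claims then follow from the formulas

$$
B'(u)=\frac{1-(1+u)e^{-u}}{(1-e^{-u})^2}>0,\qquad
B''(u)=\frac{(u/2)\coth(u/2)-1}{2\sinh^2(u/2)}>0\qquad(u\ne0).
$$

Note also that $B'(u)$ decays exponentially as $u\to-\infty$.

For $t\ne0$ and $x>0$, put

$$
H_t(x)=\frac{B(tx)}t=\frac{x}{1-e^{-tx}} .
$$

Then

$$
H_t'(x)=B'(tx)\in(0,1),\qquad H_t(x)-x=e^{-tx}H_t(x). \tag{8}
$$

For the regular polygon with all gaps and all masses equal to $h$, the sum $S(t)$ is geometric and equals

$$
S_h(t):=H_t(h)\big(e^{t(2\pi-2h)}-1\big).
$$

The next lemma says that $S_h$ satisfies the gap identity for every $h$, whether or not $2\pi/h$ is an integer.

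**Lemma 5.** *For every $h\in(0,2\pi)$,*

$$
\int_{\mathbb R}p(th)\,S_h(t)\,\nu(t)\,dt=-h^2w'(h),
$$

*and the integral converges absolutely.*

*Proof.* We have $p(th)H_t(h)=h\,e^{th}\big(1-B(-th)\big)$. So the integral equals

$$
h\int_{\mathbb R}\big(1-B(-th)\big)e^{t(2\pi-h)}\nu(t)\,dt
-h\int_{\mathbb R}\big(1-B(-th)\big)e^{th}\nu(t)\,dt .
$$

Both integrals converge absolutely, because $B$ grows at most linearly and both $h$ and $2\pi-h$ lie in $(0,2\pi)$.

In the first integral, replace $t$ by $-t$ and use $\nu(-t)=e^{2\pi t}\nu(t)$. By (7) and (4), the whole expression becomes

$$
h\int_{\mathbb R}\big(B(-th)-B(th)\big)e^{th}\nu(t)\,dt
=-h^2\int_{\mathbb R}t\,e^{th}\nu(t)\,dt=-h^2w'(h).\qquad\square
$$

**Lemma 6.** *Let $h\in(0,2\pi)$. For $x>0$, define*

$$
K_h(x)=\int_{\mathbb R}p(th)\,B'(tx)\,\nu(t)\,dt .
$$

*Then $K_h$ is positive and locally bounded on $(0,\infty)$, and*

$$
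K_h(x)<w(h)\qquad\text{for all }x\ge h .
$$

*Proof.* The integrand is positive for $t\neq0$. It decays exponentially as $t\to+\infty$ because $h<2\pi$. It decays exponentially as $t\to-\infty$, locally uniformly in $x>0$, because of the factor $B'(tx)$. This proves the first assertion.

Now let $x\ge h$. We estimate the two half-lines separately.

*Positive $t$.* For $u>0$ we have $p(u)<e^u-e^{-u}$. Since $B'<1$,

$$
\int_0^\infty p(sh)B'(sx)\nu(s)\,ds<\int_0^\infty\big(e^{sh}-e^{-sh}\big)\nu(s)\,ds. \tag{9}
$$

*Negative $t$.* Put $k(u)=p(-u)B'(-u)$ for $u>0$. For $s>0$, (7) gives $B'(-sx)\le B'(-sh)$, and (4) gives $\nu(-s)\le\sigma(s)$. Hence

$$
\int_0^\infty p(-sh)B'(-sx)\nu(-s)\,ds\le\int_0^\infty k(sh)\,\sigma(s)\,ds. \tag{10}
$$

Write $b(u)=B(-u)=u/(e^u-1)$, so that $k(u)=(1-e^{-u}-u)\,b'(u)$. Differentiating $(e^u-1)b(u)=u$ gives $(1-e^{-u})b'(u)=e^{-u}-b(u)$. Therefore

$$
e^{-u}-k(u)=b(u)+ub'(u)=\frac{d}{du}\,\frac{u^2}{e^u-1}.
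$$

The function $u^2/(e^u-1)$ is positive on $(0,\infty)$ and tends to $0$ at both ends. It follows that

$$
\int_0^v k(sh)\,ds\le\int_0^v e^{-sh}\,ds\qquad\text{for all }v\in[0,\infty].
$$

Since $\sigma$ is nonincreasing, each set $\{s>0:\sigma(s)>\ell\}$ is an interval $(0,v)$ up to a null set. Integrating the last inequality over the levels $\ell>0$ gives

$$
\int_0^\infty k(sh)\,\sigma(s)\,ds\le\int_0^\infty e^{-sh}\sigma(s)\,ds
=\int_0^\infty e^{-sh}\big(\nu(s)+\nu(-s)\big)\,ds. \tag{11}
$$

Combining (9), (10) and (11), we obtain

$$
K_h(x)<\int_0^\infty\big(e^{sh}\nu(s)+e^{-sh}\nu(-s)\big)\,ds=w(h).\qquad\square
$$

## 5. Proof of Theorem 2

**Step 1. Choice of the gap.** Consider the $2n$ pairs consisting of a body and one of its two adjacent gaps. Choose a pair that minimizes

$$
\frac{\text{mass of the body}}{\text{length of the gap}} .
$$

The system (3) is preserved by rotations and reflections. It is also preserved, with a new value of $\Lambda$, when all masses are multiplied by the same positive constant.

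We may therefore assume that the minimum equals $1$. In the notation of Section 3, we may also assume that the chosen pair consists of body $n-1$ and the gap $[-h,0]$. Every mass is now at least as large as the length of each adjacent gap, and equality holds for the chosen pair:

$$
m_{n-1}=h,\qquad m_0\ge\max(h,d_1),\qquad m_j\ge\max(d_j,d_{j+1})\quad(1\le j\le n-1). \tag{12}
$$

**Step 2. Telescoping.** For $t\ne0$ and $1\le j\le n-1$, define

$$
\varepsilon_j(t)=m_j-\big[d_j+H_t(d_{j+1})-H_t(d_j)\big].
$$

By (8) and the mean value theorem, the bracket equals $(1-\tau)d_j+\tau d_{j+1}$ for some $\tau\in(0,1)$. Hence (12) gives

$$
\varepsilon_j(t)\ge0,\quad\text{with equality only if }m_j=d_j=d_{j+1}. \tag{13}
$$

The second identity in (8) gives

$$
\big(m_j-\varepsilon_j(t)\big)e^{tx_j}=H_t(d_{j+1})\,e^{tx_j}-H_t(d_j)\,e^{tx_{j-1}} .
$$

Put

$$
E(t)=\sum_{j=1}^{n-1}\varepsilon_j(t)e^{tx_j}\ge0 .
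$$

Sum the preceding identity over $1\le j\le n-1$. Since $x_0=0$, $x_{n-1}=2\pi-h$ and $d_n=m_{n-1}=h$, we get

$$
S(t)+he^{t(2\pi-h)}-E(t)=H_t(h)e^{t(2\pi-h)}-H_t(d_1).
$$

Using $H_t(h)-h=e^{-th}H_t(h)$, we rewrite this as

$$
S(t)=S_h(t)-\big(H_t(d_1)-H_t(h)\big)+E(t). \tag{14}
$$

**Step 3. Substitution in the gap identity.** Multiply (14) by $p(th)\nu(t)$ and integrate over $\mathbb R$.

- By Lemma 4, the term $S$ gives $(h-m_0)w(h)-h^2w'(h)$.
- By Lemma 5, the term $S_h$ gives $-h^2w'(h)$.
- By (8) and Tonelli's theorem, the term $H_t(d_1)-H_t(h)$ gives the oriented integral $\int_h^{d_1}K_h(x)\,dx$. This is finite by Lemma 6.

These three integrals converge absolutely, so the integral involving $E$ does too. The terms $h^2w'(h)$ cancel, leaving

$$
\int_{\mathbb R}p(th)\,E(t)\,\nu(t)\,dt
+\left[(m_0-h)\,w(h)-\int_h^{d_1}K_h(x)\,dx\right]=0. \tag{15}
$$

**Step 4. Both terms vanish.** The first term of (15) is nonnegative. So is the bracket:

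- If $d_1\le h$, this follows from $m_0\ge h$ and $K_h>0$.
- If $d_1>h$, we use $m_0\ge d_1$. The bracket is then at least $\int_h^{d_1}\big(w(h)-K_h(x)\big)\,dx$, which is positive by Lemma 6.

Hence both terms of (15) are zero. Since $p(th)\nu(t)>0$ for $t\ne0$, there is a $t\ne0$ with $E(t)=0$. By (13), $m_j=d_j=d_{j+1}$ for all $1\le j\le n-1$. As $d_n=h$, this means that

$$
d_1=\dots=d_n=h,\qquad m_1=\dots=m_{n-1}=h .
$$

The bracket in (15) now equals $(m_0-h)w(h)$, so $m_0=h$ as well. All gaps are equal and all masses are equal. This proves Theorem 2, and hence Theorem 1. $\blacksquare$

## 6. A consequence, and what remains open

The same result holds for rings around a central body.

**Corollary 7.** *Let $0<\alpha\le1$. Consider a central configuration in which one body lies at the center of mass and the other $n\ge2$ bodies lie on a circle centered at that point. Then these $n$ bodies have equal masses and form a regular polygon.*

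*Proof.* Normalize as in Section 2. A central body of mass $M$ contributes $Mq_i$ to the left side of the $i$-th equation of (1). The bodies on the circle therefore satisfy (3) with $w=w_\alpha$ and $\Lambda=2(\lambda-M)$. Apply Lemma 3 and Theorem 2. $\square$

Together with the vortex case in [4], Theorem 1 answers Problem 12 of [1] for all $0\le\alpha\le1$. In the notation of [1], this is the range $-3/2\le a\le-1$. We do not settle the potentials with $\alpha>1$, which are steeper than Newton's. For those exponents the function $\sigma$ of Lemma 3 is increasing, and inequality (11) fails.
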